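\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\optf}{\mathrm{OPT}_{\mathrm{fr}}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Top}{\mathrm{Top}}

\title{Approximating the Optimal Online Policy for\\ General Caching and $k$-Server}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When page requests come from a known stochastic source, the optimal \emph{online} policy $\opt$ can be approximated within a constant factor. We study the same benchmark for the two standard generalizations of paging: caching with arbitrary sizes and costs, and the $k$-server problem. The source may have arbitrary correlations, and we access it only through a conditional sampler.

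\smallskip
Let $N$ bound the size, horizon and numerical range of the instance. In time quasi-polynomial in $N$ we obtain a constant-factor approximation for general caching and a $(1+\varepsilon)$-approximation for fractional $k$-server on every metric. For integral $k$-server on $n$ points we obtain a factor $O(\log n)$ with exactly $k$ servers, and a factor $O(\log\log N)$ with $O(k\log\log N)$ servers. The guarantees inherited from competitive analysis are $O(\log k)$ for general caching and $O(\log^2k)$ for $k$-server.

\smallskip
Two ideas drive the proofs. First, an infeasible online plan can be repaired online at a polylogarithmic multiple of its offline repair cost. This gives an exact penalty that polylogarithmically many rounds of nested sampling can minimize. Second, fractional $k$-server solutions on arbitrary metrics can be rounded online, with extra servers, by a scheme that pays the distortion of a tree embedding only on rare events.
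\end{abstract}

\section{Introduction}

Distributional paging measures an eviction rule against $\opt$, the best policy that knows the law of the requests but not their realization. Karlin, Phillips, and Raghavan~\cite{KPR} gave a constant-factor approximation for Markov sources. Lund, Phillips, and Reingold~\cite{LPR} introduced the dominating distribution algorithm, Pabbaraju and Vakilian~\cite{PV} proved that its ratio is at most $2$, and Vakilian~\cite{V} showed that this analysis is tight. So for paging, knowledge of the source removes the logarithmic loss of competitive analysis.

These results compare pages by which one returns first. Such a comparison no longer suffices when pages differ in size and cost, or when servers move in a metric space. For correlated requests, the best efficient guarantees we know in those settings come from algorithms that ignore the source. They are $O(\log k)$ for general caching~\cite{ACER} and, by a recent preprint, $O(\log^2k)$ for $k$-server~\cite{OAI}. Both are tight against the offline optimum~\cite{FKL,BCR}. Computing $\opt$ by dynamic programming takes time exponential in $k$, even for a Markov source. We ask whether knowledge of the source can be exploited efficiently in these problems too.

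\paragraph{Our contribution.}
Let $n$ be the number of pages or points and $T$ the horizon. Costs and nonzero distances are integers in $[1,\Delta]$. Put $N:=\max\{16,n,k,T,\Delta,1/\varepsilon\}$, where $\varepsilon=1$ if no accuracy is specified. \emph{Quasi-polynomial time} means $\exp(\varepsilon^{-2}\log^{O(1)}N)$. We assume only that the future of the source can be sampled given its past. This covers explicitly given Markov chains and independent inter-arrival sources.

\begin{theorem}\label{thm:cache}
For general caching under any source, there is a randomized quasi-polynomial-time policy of expected eviction cost $O(1)\cdot\opt$.
\end{theorem}

\begin{theorem}\label{thm:frac}
For $k$-server on any metric, under any source, there is a randomized quasi-polynomial-time fractional policy whose expected cost is at most $1+\varepsilon$ times that of the best fractional online policy.
\end{theorem}

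To use Theorem~\ref{thm:frac} we must round online. Constant-factor rounding is known for the line and for hierarchically separated trees (HSTs); see~\cite{CC}. On other metrics the standard route is a tree embedding, which loses $O(\log n)$. Our third theorem avoids that loss by using extra servers. It makes no stochastic assumption.

\begin{theorem}\label{thm:round}
On any metric, a fractional $k$-server solution of cost $\Gamma$, chosen obliviously, can be rounded online in polynomial time to a randomized solution with $O(k\log\log N)$ servers and expected cost $O(\log\log N)\cdot\Gamma+1$. The servers start on the $k$ initial points, in numbers chosen by the algorithm.
\end{theorem}

\begin{corollary}\label{cor:server}
Under any source, the optimal online $k$-server policy can be approximated in quasi-polynomial time within a factor of
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
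\item $O(\log n)$ on every metric, with $k$ servers;
\item $O(1)$ on every $\tau$-HST with $\tau>5$, with $k$ servers;
\item $O(\log\log N)$ on every metric, with $O(k\log\log N)$ servers.
\end{enumerate}
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{@{}lllc@{}}
\toprule
Problem & Resources & Reference & Ratio\\
\midrule
General caching & cache size $k$ & \cite{ACER} & $O(\log k)$\\
 & cache size $k$ & Theorem~\ref{thm:cache} & $O(1)$\\
\midrule
$k$-server, any metric & $k$ servers & \cite{OAI} & $O(\log^2k)$\\
 & mass $k$, fractional & Theorem~\ref{thm:frac} & $1+\varepsilon$\\
 & $k$ servers & Corollary~\ref{cor:server}(a) & $O(\log n)$\\
 & $O(k\log\log N)$ servers & Corollary~\ref{cor:server}(c) & $O(\log\log N)$\\
\bottomrule
\end{tabular}
\caption{Guarantees against $\opt$ for arbitrary sources. The earlier bounds also hold against the offline optimum and need no sampler. Ours take quasi-polynomial time.}
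\end{table}

The results fall short of a complete answer in two ways. The running times are not polynomial. We also do not obtain a constant factor on general metrics with exactly $k$ integral servers; there, Corollary~\ref{cor:server}(a) improves on $O(\log^2k)$ only when $\log n=o(\log^2k)$.

\subsection{Technical Overview}

\paragraph{Replacing feasibility by a penalty.}
The best fractional policy solves a linear program with variables for every history. A gradient method can be run on this program implicitly, but each round multiplies the running time by about $T$. We can therefore afford only polylogarithmically many rounds, which is too few to make the constraint violations polynomially small.

Instead we charge a plan $\Lambda$ times its \emph{deficiency}, the cost of making it feasible with hindsight. The penalty is convex, and its slope in each coordinate is at most $\Lambda$ times the cost of that coordinate. Multiplicative updates then reach \emph{relative} error $\varepsilon$ in $O(\Lambda^2\varepsilon^{-2}\log N)$ rounds.

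It remains to repair a plan online at $\Lambda=\log^{O(1)}N$ times its expected deficiency. For caching we buy the running maximum of the posterior of the offline repair. For $k$-server an excessive move can create a new violation, so we follow lower-tail averages of the posterior on a tree, with hysteresis. In both cases the polylogarithmic loss affects only the running time.

\paragraph{Paying for the tree only on rare events.}
To round, we let $Ck$ independent walkers follow the fractional flow. Their expected cost is $C\Gamma$, and they miss a given request with probability $e^{-\Omega(C)}$. A random tree is used only to correct shortages. Inside a subtree of small mass we rearrange the walkers' own servers. A shortage whose parent has large mass is filled from a thin reserve. With $C=\Theta(\log\log N)$, corrections are rare enough to absorb all polylogarithmic losses.

\subsection{Related Work}

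\paragraph{Known sources.}
Dehghani et al.~\cite{DEH} approximate the best online $k$-server policy for \emph{independent} requests, within $3$ on the line and $O(\log n)$ in general. Christou~\cite{Chr} treats i.i.d.\ requests against the offline optimum. Coester and Tudose~\cite{CT} solve Markov metrical task systems in time polynomial in the number of states, which is $\binom nk$ for $k$-server. Chawla and Christou~\cite{ChC} obtain a constant ratio for stochastic weighted caching when next-request times are predicted perfectly.

\paragraph{Techniques we build on.}
Running mirror descent on all histories while evaluating only those needed is an idea of Zhang and Jaillet~\cite{ZJ}; earlier nested-simulation schemes include~\cite{KMN,CG}. The update rule is a form of exponentiated gradient~\cite{KW}. Following the posterior of an offline solution is the posterior matching of Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS}. Hysteresis for $k$-server appears in~\cite{CC}. Constant-factor online rounding for general caching is due to Adamaszek et al.~\cite{ACER}, building on~\cite{BBN}, and we include a short version for completeness. Our additions are the repair-based penalty with its multiplicative guarantee, the repair of signed $k$-server plans, and Theorem~\ref{thm:round}.

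\section{Preliminaries}

\paragraph{Sources and policies.}
A \emph{scenario} $\omega=(\xi_1,\dots,\xi_T)$ is drawn from a distribution of finite support, and $\xi_t$ determines the request $r_t\in V$, where $|V|=n$. A policy acts at step $t$ after seeing the history $h_t=(\xi_1,\dots,\xi_t)$. Given a history of positive probability, the \emph{sampler} returns a scenario from the conditional law, and one call counts as one step. We write $\opt$ for the least expected cost of a policy. We assume that $1/\varepsilon$ is a positive integer.

In \emph{general caching}, page $p$ has an integer size $\ell_p\in[1,k]$, and evicting it costs $c_p$. After step $t$ the cache must contain $r_t$ and have total size at most $k$. Charging for fetches instead changes the cost of any policy by at most $k\Delta$. In \emph{$k$-server}, $k$ servers start at distinct points of a metric $(V,d)$, one of them must occupy $r_t$ after step $t$, and the cost is the distance traveled.

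\paragraph{Fractional plans.}
Both problems have a set $A$ of actions with costs $c_i\in[1,\Delta]$. A \emph{plan} is a vector $f\in\mathbb{R}_{\ge0}^{[T]\times A}$, and its cost is $c(f):=\sum_{t,i}c_if_{t,i}$.

For caching, $A=V$. The \emph{hole vector} $x_0$ is the indicator of the pages outside the initial cache. We set $x_t(r_t)=0$ and $x_t(p)=x_{t-1}(p)+f_{t,p}$ for $p\ne r_t$. The plan is feasible if, for all $t$,
\[
x_t\in\mathcal P_t:=\operatorname{conv}\{\one_X: X\subseteq V\setminus\{r_t\},\ \ell(V\setminus X)\le k\}+\mathbb{R}^V_{\ge0}.
\]
For $k$-server, $A$ consists of the ordered pairs of distinct points, with $c_{uv}=d(u,v)$. Let $y_0$ be the initial configuration and $y_t=y_{t-1}+\sum_{u,v}f_{t,uv}(\one_v-\one_u)$. This vector may have negative entries. The plan is feasible if $y_t\ge\one_{r_t}$ coordinatewise for all $t$.

An \emph{adapted plan} assigns a plan to every scenario so that $f_t$ depends only on $h_t$. Let $\optf$ be the least expected cost of an adapted plan that is always feasible. Then $\optf\le\opt$, and some optimal adapted plan $f^*$ has all entries at most $k$.

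\begin{observation}\label{obs:one}
For guarantees relative to $\optf$, we may assume $\optf\ge1$.
\end{observation}
\begin{proof}
Wait until the first step at which the zero plan is infeasible, and then solve the instance conditioned on that history. Any feasible plan can postpone its earlier actions to that step at no extra cost. Hence $\optf$ is the expectation of the conditional optima, with value zero if there is no such step. In each conditional instance, the first request forces at least one unit of movement or eviction.
\end{proof}

\paragraph{Trees.}
For $z\in\mathbb{R}^V$ with sum zero, let $\|z\|$ be the least cost of a flow with divergence $z$.

\begin{theorem}[Fakcharoenphol, Rao, and Talwar~\cite{FRT}]\label{thm:frt}
One can sample in polynomial time a rooted tree with leaf set $V$, all leaves at depth $H=O(\log2\Delta)$, and edge weights $O(\Delta)$ that drop by a factor of $8$ per level, whose metric $d'$ satisfies $d\le d'$ and $\E\,d'(u,v)=O(\log n)\,d(u,v)$ for all $u,v$.
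\end{theorem}

Let $w_e$ be the weight of the edge above node $e$. Sums involving $w_e$ omit the root. Write $z(e)$ for the sum of $z$ over the leaves below $e$. For $z$ independent of the tree,
\begin{equation}\label{eq:stretch}
\E\sum_ew_e|z(e)|\le O(\log n)\|z\|.
\end{equation}
Fix a leaf $\rep(e)$ below each node, choosing an initial server position whenever possible. A function $u$ on the nodes defines a vector on $V$,
\[
\iota(u):=\sum_e\Big(u(e)-\sum_{e'\text{ child of }e}u(e')\Big)\one_{\rep(e)}.
\]
We call the bracket the \emph{coefficient} of $e$. The representatives of $e$ and its parent are within distance $3w_e$. So if $u$ and $u'$ agree at the root, then
\begin{equation}\label{eq:iota}
\|\iota(u)-\iota(u')\|\le3\sum_ew_e|u(e)-u'(e)|.
\end{equation}

\section{A Penalized Program and Its Solution by Nested Sampling}

\subsection{The Deficiency of a Plan}

Define $D(f,\omega):=\min\{c(g):g\ge0,\ f+g\text{ is feasible for }\omega\}$. We call a minimizer $g$ an \emph{offline repair}.

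\begin{lemma}\label{lem:def}
In both problems, $D(\cdot,\omega)$ is finite and convex, and $|D(f,\omega)-D(f',\omega)|\le c(|f-f'|)$. An offline repair and a subgradient can be computed in polynomial time.
\end{lemma}
\begin{proof}
The deficiency is the value of a feasible linear program in which $f$ enters only the right-hand side. It is therefore convex, and an optimal dual vertex gives a subgradient. The program has polynomial size. For caching this holds because the knapsack dynamic program represents the convex hull in $\mathcal P_t$ as a projection of the unit flows in a network with $O(nk)$ nodes.

Let $g'$ repair $f'$. For caching, $g'+(f'-f)^+$ repairs $f$. For $k$-server, add to this the reversal of the flow $(f-f')^+$. In both cases the extra cost is at most $c(|f-f'|)$.
\end{proof}

\subsection{The Multiplicative Update}

\begin{proposition}\label{prop:engine}
For every integer $\Lambda\ge1$ there is a random adapted plan $f$, with entries in $(0,N]$ and randomness independent of the scenario, such that
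\[
\E[c(f)+\Lambda D(f,\omega)]\le(1+\varepsilon)\optf .
\]
Its value at any history can be computed in time $N^{O(\Lambda^2\varepsilon^{-2}\log N)}$.
\end{proposition}
\begin{proof}
Put $F_\omega:=c(\cdot)+\Lambda D(\cdot,\omega)$ and
\[
B:=\Lambda+1,\qquad\eta:=\frac{\varepsilon}{2B^2},\qquad\delta:=\frac1{T|A|\Delta},\qquad J:=\Big\lceil\frac{2(1+\ln(N/\delta))}{\varepsilon\eta}\Big\rceil .
\]
For every round $j\le J$ and history $h$, draw an independent \emph{seed} scenario $\omega^{j,h}$ from the law conditioned on $h$.

Let all entries of $f^1$ equal $\delta$. Given the positive adapted plan $f^j$, let $\gamma^j(\omega)$ be a subgradient of $F_\omega$ at $f^j(\omega)$, chosen by a fixed rule. For a history $h$ of length $t$, set
\[
G^j_i(h):=\gamma^j_{t,i}(\omega^{j,h})/c_i,\qquad
f^{j+1}_i(h):=\min\{N,\ f^j_i(h)\,(1-\eta G^j_i(h))\}.
\]
Since $f^j(\omega)$ lies in the open orthant, Lemma~\ref{lem:def} gives $|G^j_i|\le B$. As $\eta B\le1/2$, the new plan is positive. The output is $f^j$ for a uniformly random $j\in[J]$.

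\smallskip
\emph{Progress.} Let $\phi(a,b):=b-a+a\ln(a/b)\ge0$, and let
\[
\Phi_j:=\E\sum_{t,i}c_i\,\phi\big(f^*_i(h_t),f^j_i(h_t)\big).
\]
Truncating $b$ at $N\ge a$ does not increase $\phi(a,b)$. Also $-\ln(1-s)\le s+s^2$ for $|s|\le1/2$. Hence
\[
\Phi_{j+1}-\Phi_j\le-\eta\,\E\sum_{t,i}c_iG^j_i(h_t)\big(f^j_i(h_t)-f^*_i(h_t)\big)+\eta^2B^2\optf .
\]
Condition on the seeds of the rounds before $j$, which determine $f^j$. The mean of $c_iG^j_i(h)$ is then $\E[\gamma^j_{t,i}(\omega)\mid h_t=h]$. Both $f^j$ and $f^*$ are adapted, so the expectation of the sum above equals
\[
\E\langle\gamma^j(\omega),f^j(\omega)-f^*(\omega)\rangle\ \ge\ \E F_\omega(f^j)-\optf .
\]
Here we used convexity and $D(f^*,\omega)=0$. Finally, $c(f^1)\le1\le\optf$ gives $\Phi_1\le(1+\ln(N/\delta))\optf$. Summing over the rounds,
\[
\frac1J\sum_{j=1}^J\E F_\omega(f^j)\le\optf+\frac{\Phi_1}{\eta J}+\eta B^2\optf\le(1+\varepsilon)\optf .
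\]

\emph{Running time.} Draw each seed when it is first needed, and store it. Evaluating $f^{j+1}(h)$ takes one linear program and evaluations of $f^j$ at the $T$ prefixes of $\omega^{j,h}$, one of which is $h$. So at most $(T+1)^J$ programs are solved. The dual vertices have polynomial bit length regardless of $f^j$, so all numbers have bit length polynomial in $J$ and $N$.
\end{proof}

In the repair lemmas below, $f$ is a fixed adapted plan that we can evaluate. We apply them after conditioning on the randomness of Proposition~\ref{prop:engine}.

\section{A Constant-Factor Approximation for General Caching}

\subsection{Repairing a Plan Online}

\begin{lemma}\label{lem:repair-cache}
There is $\Lambda=O(\log N)$ with the following property. Using $N^{O(1)}$ time, samples and evaluations of $f$, one can compute online a plan $g$ such that $f+g$ is always feasible and $\E\,c(g)\le\Lambda\,\E D(f,\omega)+1$.
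\end{lemma}
\begin{proof}
Consider $p\in V$ and $0\le a\le T$. If $a=0$ or $r_a=p$, the \emph{interval} $(p,a)$ consists of the steps after $a$ and before the next request to $p$. Let $Z_{p,a}(\omega)$ be the amount of $p$ evicted in this interval by a fixed offline repair, truncated at $1$. For all other pairs let $Z_{p,a}=0$. Then $\sum_{p,a}c_pZ_{p,a}\le D(f,\omega)$.

Put $\zeta:=1/(2n(T+1)\Delta)$ and $m:=(T/\zeta)^2$. At step $t$, draw $m$ fresh continuations of $h_t$. For each $p\ne r_t$, compute the sample mean of $Z_{p,a}$ for its current interval. If the amount of $p$ evicted by $g$ in this interval is smaller, raise it to that mean.

The set $\mathcal P_t$ is convex, upward closed, and closed under truncating coordinates at $1$. For each continuation, adding its $Z$-values to the hole vector of $f$ gives a point of $\mathcal P_t$. The same holds for their mean, so $f+g$ is feasible.

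By Doob's maximal inequality,
\[
\E\max_t\E[Z_{p,a}\mid h_t]\le\int_0^1\min\{1,\E Z_{p,a}/s\}\,ds\le\zeta+\ln(1/\zeta)\,\E Z_{p,a}.
\]
The sampling errors add at most $T/\sqrt m=\zeta$ in expectation. Multiplying by $c_p$ and summing over the $n(T+1)$ pairs proves the lemma with $\Lambda=\lceil\ln(1/\zeta)\rceil$.
\end{proof}

\subsection{Rounding}

\begin{lemma}[cf.~\cite{ACER,BBN}]\label{lem:round-cache}
A feasible caching plan $f$ can be rounded online, in polynomial time, to a randomized policy of expected cost $O(c(f))$.
\end{lemma}
\begin{proof}
Round the costs up to powers of $8$. Let $S_t:=\{p:x_t(p)\ge1/8\}$. Each $p\notin S_t$ has $\lfloor8nx_t(p)\rfloor<n$ \emph{atoms}, which carry its size and cost. Pages in $S_t$ have no atoms. The pages entering $S_t$ have total cost $O(c(f))$, and the atoms inserted or deleted have total cost $O(n\,c(f))$.

We maintain two assignments of atoms to $n$ \emph{members}. The policy picks one member uniformly at random. It keeps out of the cache the set $S_t$ and all pages whose atoms that member holds, and it fetches pages only on request. We show that inserting or deleting an atom of cost $8^i$ causes reassignments of total cost $O(8^i)$. This proves the cost bound.

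\smallskip
\emph{First assignment.} Treat each size class $[2^s,2^{s+1})$ separately. Every atom is assigned, and no member holds two atoms of one page. For each $j$, the members' counts of atoms of cost at least $8^j$ differ by at most one.

Give a new atom to any member lacking its page. After an insertion or deletion, restore balance for $j=i,i-1,\dots,0$. If the largest and smallest counts at level $j$ differ by at least two, then balance at level $j+1$ implies that the first member holds more atoms of cost exactly $8^j$ than the second. Transfer one whose page the second member lacks.

Choose an integer $a$ such that the old counts at level $j$ lie in $\{a,a+1\}$ and the new mean lies in $[a,a+1]$. Each transfer reduces the total distance of the counts from $\{a,a+1\}$. The number $t_j$ of transfers at level $j$ thus satisfies $t_j\le1+2\sum_{j'>j}t_{j'}$. Hence $t_j\le3^{i-j}$, and the total cost is $O(8^i)$.

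\smallskip
\emph{Second assignment.} Add $n$ permanent dummy atoms of size $0$ whose cost exceeds all others. Let $\Top_j$ be the $n$ largest atoms of cost at least $8^j$, with ties broken consistently. Every atom of $\Top_j$ either has cost $8^j$ or belongs to $\Top_{j+1}$. Maintain bijections $\pi_j$ from $\Top_j$ to the members, with $\pi_j=\pi_{j+1}$ on $\Top_j\cap\Top_{j+1}$. An atom of cost $8^j$ in $\Top_j$ is held by its image under $\pi_j$. In particular, every member holds an atom of $\Top_0$.

One operation changes each $\Top_j$ with $j\le i$ by at most one swap. Update the bijections from $j=i$ downward. An atom of cost $8^j$ keeps its member unless a value forced by $\pi_{j+1}$ displaces it. If $m_j$ atoms receive new values under $\pi_j$, then $m_j\le2(m_{j+1}+1)+1$ and $m_{i+1}=0$. The total cost is again $O(8^i)$.

\smallskip
\emph{Feasibility.} The page $r_t$ has no atoms and is not in $S_t$. Suppose $R:=\ell(V\setminus S_t)-k>0$. Every set $X$ in the definition of $\mathcal P_t$ satisfies $\ell(X\setminus S_t)\ge R$, so
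\[
\sum_{p\notin S_t}\min\{\ell_p,R\}\,x_t(p)\ge R .
\]
The sizes of all atoms, truncated at $R$, therefore sum to at least $7nR$.

If at least $n$ atoms have size at least $R$, the second assignment gives one of them to every member. Otherwise the atoms of size less than $R$ have total size at least $6nR$. Let $a_s$ count the atoms in size class $s$. The first assignment then gives every member distinct pages of total size at least
\[
\sum_{s:\,2^s<R}2^s(a_s/n-1)\ge3R-2R=R.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cache}}

Apply Proposition~\ref{prop:engine} with $\varepsilon=1$ and the $\Lambda$ of Lemma~\ref{lem:repair-cache}, and repair the resulting plan. The repaired plan is feasible and has expected cost at most
\[
\E[c(f)+\Lambda D(f,\omega)]+1\le3\,\optf .
\]
Lemma~\ref{lem:round-cache} turns it into a policy of expected cost $O(\optf)=O(\opt)$. The total running time is $N^{O(\log^3N)}$.\qed

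\section{An Approximation Scheme for Fractional $k$-Server}

Write $\TV(a):=\sum_{t=1}^T|a_t-a_{t-1}|$ for a real sequence $a_0,\dots,a_T$.

\subsection{Following a Posterior Probability}

A posterior probability can fluctuate much more than the event it predicts. A narrow multiplicative tolerance removes most of this fluctuation.

\begin{lemma}\label{lem:track}
Let $I_0,\dots,I_T$ be $\{0,1\}$-valued functions of the scenario, with $I_0$ constant. Let $\beta\in(0,1]$, $\zeta\in(0,1/2)$, and $a_t:=\E[I_t\mid h_t]+\zeta$. There is a process $\psi$ with $a_t\le\psi_t\le(1+\beta)a_t$ and
\[
\E\TV(\psi)=O(\beta^{-1}\log(1/\zeta))\,\E\TV(I).
\]
\end{lemma}
\begin{proof}
Let $\kappa:=\sqrt{1+\beta}$ and $g_l:=a_0\kappa^l$. Cover $[\zeta,1+\zeta]$ by $O(\beta^{-1}\log(1/\zeta))$ consecutive bands $[g_l,g_{l+1}]$, starting at $l=l_0$. Band $l$ has a bit $b_l$. It becomes $1$ when $a_t\ge g_{l+1}$, becomes $0$ when $a_t\le g_l$, and otherwise keeps its value. Put
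\[
\psi_t:=g_{l_0+1}+\sum_lb_l\,(g_{l+2}-g_{l+1}).
\]
If $a_t$ lies in band $l$, all lower bits are $1$ and all higher bits are $0$. Thus $\psi_t\in\{g_{l+1},g_{l+2}\}\subseteq[a_t,(1+\beta)a_t]$.

Put $\upsilon:=\E\TV(I)$ and fix a band. Since $a_0$ is a grid point, either $a_0\le g_l$ or $a_0\ge g_{l+1}$. In the first case let $Y_t:=(a_t-g_l)^+$. Jensen's inequality gives
\[
\E[Y_t-Y_{t-1}\mid h_{t-1}]\ge-\E[\,|I_t-I_{t-1}|\mid h_{t-1}].
\]
So the increments of $Y$ over steps that begin with $b_l=1$ have expected sum at least $-\upsilon$. The increments over the other steps sum to at least $g_{l+1}-g_l$ times the number of switches to $1$. All increments together sum to $Y_T$, and $\E Y_T\le\E|I_T-I_0|\le\upsilon$.

The expected number of switches in both directions is therefore at most $4\upsilon/(g_{l+1}-g_l)$, and the band contributes at most $4\kappa\upsilon$ to $\E\TV(\psi)$. The second case is symmetric, with $Y_t:=(g_{l+1}-a_t)^+$.
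\end{proof}

\subsection{Repairing a Plan Online}

\begin{lemma}\label{lem:repair-server}
There is $\Lambda=O(\log^3N)$ with the following property. Let $f$ have entries at most $N$. Using $N^{O(1)}$ time, samples and evaluations of $f$, one can compute online a plan $g$ such that $f+g$ is always feasible and $\E\,c(g)\le\Lambda\,\E D(f,\omega)+\varepsilon$.
\end{lemma}
\begin{proof}
Let $Z_t(\omega)\in\mathbb{R}^V$ be the net displacement caused by a fixed offline repair through step $t$. Then $Z_0=0$, each $Z_t$ has sum zero, and
\begin{equation}\label{eq:offline}
y_t+Z_t\ge\one_{r_t},\qquad\sum_t\|Z_t-Z_{t-1}\|\le D(f,\omega).
\end{equation}
Reversing $f$ and serving the requests greedily shows that $D(f,\omega)\le U$ for some $U=N^{O(1)}$. Sample a tree by Theorem~\ref{thm:frt}. Every subtree total $Z_t(e)$ lies in $[-U,U]$.

\smallskip
\emph{Step 1: lower-tail averages.} For a random variable $Z\in[-U,U]$ with distribution function $F$, and for $\theta\in(0,1]$, let
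\begin{equation}\label{eq:tail}
L_\theta(Z):=U-\int_{-U}^U\min\{1,F(s)/\theta\}\,ds .
\end{equation}
This is the mean of the lowest $\theta$-fraction of $Z$. Equivalently, it is the minimum of $\E[ZW]$ over weights $0\le W\le1/\theta$ with $\E W=1$. Hence $L_\theta$ is superadditive, nondecreasing in $\theta$, and at least the smallest value of $Z$. Put $\beta:=1/(H+1)$ and $\theta_j:=(1+\beta)^{-j}$, so that $\theta_j\ge1/3$ for $j\le H+1$.

\smallskip
\emph{Step 2: the algorithm.} At step $t$, draw $m$ fresh continuations of $h_t$, and let $\widehat L$ denote \eqref{eq:tail} under their empirical law. Start with $u_0=0$. For a node $e$ at depth $j$, let $u_t(e)$ be the point nearest to $u_{t-1}(e)$ in the interval
\begin{equation}\label{eq:band}
\big[\widehat L_{\theta_{j+1}}(Z_t(e)),\ \widehat L_{\theta_j}(Z_t(e))\big].
\end{equation}
At the root this interval is $\{0\}$. Let $g_t$ be a cheapest flow taking $\iota(u_{t-1})$ to $\iota(u_t)$.

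For an internal node $e$ at depth $j$ with children $e'$, superadditivity gives
\[
u_t(e)\ge\widehat L_{\theta_{j+1}}(Z_t(e))\ge\sum_{e'}\widehat L_{\theta_{j+1}}(Z_t(e'))\ge\sum_{e'}u_t(e').
\]
So all internal coefficients are nonnegative. All continuations share $y_t$ and $r_t$. By \eqref{eq:offline}, every leaf $v$ therefore has $u_t(v)\ge\one_{r_t}(v)-y_t(v)$. It follows that $y_t+\iota(u_t)\ge\one_{r_t}$, and $f+g$ is feasible.

\smallskip
\emph{Step 3: a reference process.} Fix the tree and a node $e$ at depth $j$. Put $\zeta:=m^{-1/2}$. For each $s\in[-U,U]$, apply Lemma~\ref{lem:track} to the indicators $I_t(s)$ of the events $Z_t(e)\le s$, obtaining $\psi_t(s)$. Define
\[
u^\circ_t:=U-\int_{-U}^U\min\{1,\psi_t(s)/\theta_j\}\,ds .
\]
Since $\int\TV(I(s))\,ds=\TV(Z(e))$,
\[
\E\TV(u^\circ)=O((H+1)\log m)\,\E\TV(Z(e)).
\]
By \eqref{eq:tail} and $\theta_j=(1+\beta)\theta_{j+1}$, the point $u^\circ_t$ is within $6U\zeta$ of the version of \eqref{eq:band} that uses the true conditional law. The empirical distribution function has expected error at most $\zeta$ at each $s$, which moves each endpoint by at most $6U\zeta$ in expectation. Let $u'_t$ be the point of \eqref{eq:band} nearest to $u^\circ_t$, with $u'_0=0$. Then $\E|u'_t-u^\circ_t|=O(U\zeta)$.

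\smallskip
\emph{Step 4: the cost.} Because $u_t(e)$ is a projection onto an interval containing $u'_t$,
\[
|u_t(e)-u_{t-1}(e)|+|u_t(e)-u'_t|=|u_{t-1}(e)-u'_t|.
\]
The triangle inequality and telescoping give $\TV(u(e))\le\TV(u')$. Hence
\[
\E\TV(u(e))\le O((H+1)\log m)\,\E\TV(Z(e))+O(TU\zeta).
\]
Multiply by $3w_e$, sum over the nodes, and use \eqref{eq:iota}, \eqref{eq:stretch} and \eqref{eq:offline}. This yields
\[
\E\,c(g)\le O((H+1)\log m\log n)\,\E D(f,\omega)+N^{O(1)}m^{-1/2}.
\]
Taking $m$ to be a large enough fixed power of $N$ makes the last term at most $1/N\le\varepsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:frac}}

Apply Proposition~\ref{prop:engine} with the $\Lambda$ of Lemma~\ref{lem:repair-server}, and repair the resulting plan. By Observation~\ref{obs:one}, the expected cost is at most $(1+\varepsilon)\optf+\varepsilon\le(1+2\varepsilon)\optf$. The running time is $N^{O(\varepsilon^{-2}\log^7N)}$. Rescaling $\varepsilon$ completes the proof.\qed

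\section{Online Rounding on Arbitrary Metrics}

Fix a feasible fractional trajectory $y_t$ of cost $\Gamma$. We first make it lazy. Start with $\mu=y_0$. At step $t$, take an optimal transport from $\mu$ to $y_t$ that leaves common mass in place, and carry out just enough of its flow into $r_t$ to reach $\mu(r_t)=1$. The cost equals the decrease in $\|\mu-y_t\|$, so the total cost is at most $\Gamma$. No point ever has mass above $1$. Each step splits into at most $n$ \emph{shifts}, each moving mass $\alpha\le1$ from one point to another.

\subsection{Walkers, Quotas, and Reserves}

Sample a tree by Theorem~\ref{thm:frt}, and independently sample $\theta$ uniformly from $[1,2]$. Let $\mu(e)$ be the mass below node $e$. The parameters are
\[
\delta:=\frac1{2H\lceil\log_2n\rceil},\qquad M_0:=\lceil a_1\log N\rceil,\qquad M:=M_0^2/\delta,\qquad C:=\lceil a_2\log\log N\rceil,
\]
where $a_1$, and then $a_2$, are sufficiently large constants. Put $p:=e^{-C/20}$. The choice of $a_2$ makes $p$ smaller than any prescribed power of $1/\log N$.

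\paragraph{Walkers.}
Start $C$ walkers at each initial point. In a shift of mass $\alpha$ from $v$ to $v'$, each walker at $v$ moves to $v'$ independently with probability $\alpha/\mu(v)$. The walkers are independent of one another. The number $\nu(e)$ of walkers below $e$ has mean $C\mu(e)$, and their expected total movement is at most $C\Gamma$.

\paragraph{Quotas.}
The \emph{quota} of $e$ is $q(e):=\lfloor\theta\mu(e)\rfloor$. It is at least the sum of the children's quotas, and the requested leaf has quota at least $1$. The function $s\mapsto\E\lfloor\theta s\rfloor=s^{-1}\int_s^{2s}\lfloor x\rfloor\,dx$ has derivative at most $4$. By monotonicity,
\begin{equation}\label{eq:floor}
\E\big|\lfloor\theta s\rfloor-\lfloor\theta s'\rfloor\big|\le4|s-s'|\qquad(s,s'\ge0).
\end{equation}

\paragraph{Reserves.}
For each depth $j<H$, let $u^j(e):=\lfloor\delta\theta\mu(e)\rfloor$ at nodes of depth at most $j$, and $u^j(e):=0$ at deeper nodes. \emph{Reserve $j$} is the configuration $\iota(u^j)$. Its coefficients are nonnegative, and a node $e$ at depth $j$ has coefficient $\lfloor\delta\theta\mu(e)\rfloor$. Together the reserves hold at most $2H\delta k\le k$ servers. By \eqref{eq:stretch}, \eqref{eq:iota} and \eqref{eq:floor}, their expected movement is $O(H\delta\log n)\,\Gamma=O(\Gamma)$.

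\paragraph{The correction.}
A node is \emph{short} if $\nu(e)<q(e)$. The root is never short. A node is \emph{marked} if it is short, or if it has a short child and $q(e)\le M$. A \emph{leader} is a marked node with no marked proper ancestor. Define
\[
z(e):=\begin{cases}
q(e)-\nu(e)&\text{if $e$ is strictly below a leader that is not short},\\
q(e)&\text{if $e$ is at or below a short leader},\\
0&\text{otherwise.}
\end{cases}
\]
The algorithm's configuration is the sum of the walkers, the reserves, and $\iota(z)$. Since $z$ vanishes at the root, the number of servers is constant and at most $(C+1)k$. Initially no node is short, and all servers are on initial points.

\subsection{Feasibility}

\begin{lemma}\label{lem:short}
Condition on the tree, on $\theta$, and on the trajectory of any one walker. At any fixed time, a node $e$ is short with probability at most $\min\{p,e^{-C\mu(e)/10}\}$.
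\end{lemma}
\begin{proof}
A short node has $q(e)\ge1$, so $\mu(e)\ge1/2$. The expected number of other walkers below $e$ is at least $C\mu(e)-1\ge(C-2)\mu(e)$. Being short requires fewer than $2\mu(e)$ of them. For $C\ge10$, the Chernoff bound gives probability at most $e^{-(C-2)\mu(e)/8}\le e^{-C\mu(e)/10}\le p$.
\end{proof}

Call a time between shifts \emph{good} if every node $e$ satisfies the following conditions.
\begin{enumerate}[label=(\roman*),itemsep=1pt,topsep=2pt]
\item If $\mu(e)\ge M_0$, then $e$ is not short.
\item If $\mu(e)\le M+2$, then $\nu(e)\le6C(M+2)$.
\item If $q(e)>M$, then the quotas of the short children of $e$ sum to at most $\lfloor\delta\theta\mu(e)\rfloor$.
\end{enumerate}

\begin{lemma}\label{lem:good}
With probability at least $1-1/(T\Delta)$, all times are good.
\end{lemma}
\begin{proof}
Fix the tree, $\theta$, a time and a node. Condition (i) fails with probability $2^{-\Omega(M_0)}$ by Lemma~\ref{lem:short}. For the other two we use the Chernoff bound $\Pr[Y\ge s]\le2^{-s}$ for $s\ge6\,\E Y$. It holds for sums of independent or negatively associated variables in $[0,1]$~\cite{DR}, and it gives (ii) directly.

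For (iii), note that $\mu(e)>M/2$. By (i) we need only consider children of mass less than $M_0$, whose quotas are at most $2M_0$. The walker counts of distinct children are negatively associated, and hence so are the indicators of being short~\cite{DR}. The sum of the quotas of these short children has mean at most $2p\,\mu(e)\le\delta\mu(e)/12$. It therefore exceeds $\delta\mu(e)/2$ with probability at most
\[
2^{-\delta\mu(e)/(4M_0)}\le2^{-M_0/8}.
\]
Moreover $\delta\mu(e)/2\le\lfloor\delta\theta\mu(e)\rfloor$, because $\delta\mu(e)\ge1$. A union bound over the $N^{O(1)}$ times and nodes finishes the proof.
\end{proof}

\begin{lemma}\label{lem:legal}
At a good time the configuration is a nonnegative integer vector, with at least $q(v)$ servers at every leaf $v$.
\end{lemma}
\begin{proof}
Consider a leader $e$ that is not short. It is an internal node. At a leaf $v$ below $e$, the walkers and the coefficient of $z$ sum to $q(v)$. Internal nodes strictly below $e$ have nonnegative coefficients, because $q$ is superadditive and $\nu$ is additive. The coefficient of $e$ is at least $\nu(e)-q(e)\ge0$.

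Now consider a short leader $e$. All coefficients at or below $e$ are nonnegative, and each leaf $v$ there has coefficient $q(v)$. The parent of $e$ is unmarked and has a short child, so its quota exceeds $M$. Its coefficient is minus the total quota of its short children. By (iii), the reserve for its depth covers this amount.

All other coefficients of $z$ are zero. A leaf that is not at or below any leader is not short, so it has at least $q(v)$ walkers.
\end{proof}

\subsection{The Cost of the Correction}

\begin{lemma}\label{lem:correction}
The expected movement of $\iota(z)$, summed over shifts that begin and end at good times, is $O(\Gamma)$.
\end{lemma}
\begin{proof}
Fix such a shift, of mass $\alpha$ from $v$ to $v'$. Let $\chi(e)$ be the absolute change in $q(e)$ plus the number of walkers that cross the edge above $e$. Call $e$ \emph{exposed} if $e$ or one of its ancestors is marked before or after the shift. Writing $z'$ for the new correction, we claim that
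\begin{equation}\label{eq:exposed}
\sum_ew_e|z'(e)-z(e)|\le O(CM)\sum_{e\text{ exposed}}w_e\chi(e).
\end{equation}

Each node is in one of three states: short, marked but not short, or unmarked. If neither $e$ nor an ancestor changes state, then the same case of the definition of $z(e)$ applies at both times. In that case $|z'(e)-z(e)|\le\chi(e)$, and the difference is zero unless $e$ is exposed.

Suppose instead that a node $e$ changes state. It is marked at one of the two times, and at that time $q(e)\le M$; for a short node this follows from (i). Thus $\mu(e)\le M+2$ at both times, and (ii) gives $q(e)+\nu(e)=O(CM)$. At either time, $|z|\le q+\nu$ at every node. The weights decrease geometrically, so the nodes at or below $e$ contribute $O(CM)\,w_e$ to the left side of \eqref{eq:exposed}. For the root, take $w_e$ to be $8$ times the weight of its children.

The state of $e$ depends only on $q$ and $\nu$ at $e$ and its children. One of these nodes therefore has $\chi\ge1$. It is exposed, it is not the root, and its weight is at least $w_e/8$. Each node is charged in this way at most twice, which proves \eqref{eq:exposed}.

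We now take expectations. If exactly one of $v,v'$ lies below $e$, then $\E\chi(e)\le(C+4)\alpha$ by \eqref{eq:floor}. Otherwise $\chi(e)=0$. A node of quota at most $M$ has at most $M$ children of positive quota. By Lemma~\ref{lem:short}, a given node is therefore exposed with probability at most
\[
2(H+1)(M+1)p .
\]
This bound holds conditionally on $\theta$ and on the trajectory of any one walker, so it applies to each term of $\chi(e)$ separately. Using \eqref{eq:iota} and \eqref{eq:stretch}, the expected cost of the shift is at most
\[
O\big(C^2M^2(H+1)\,p\log n\big)\cdot\alpha\,d(v,v').
\]
The factor in parentheses is $O(1)$ by the choice of $C$. Summing over the shifts proves the lemma.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:round} and Corollary~\ref{cor:server}}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
While all times are good, move to the configuration defined above by a minimum-cost matching. Lemma~\ref{lem:legal} shows that this is possible and serves every request. The walkers, the reserves and the correction have expected costs at most $C\Gamma$, $O(\Gamma)$ and $O(\Gamma)$, respectively.

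Goodness can be checked before moving. At the first time that is not good, abandon the construction and serve each remaining request with an arbitrary server. This costs at most $T\Delta$, so by Lemma~\ref{lem:good} it adds at most $1$ in expectation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:server}]
Take the fractional policy of Theorem~\ref{thm:frac} with $\varepsilon=1$, and make it lazy. Its trajectory does not depend on the randomness used for rounding. Part (c) follows from Theorem~\ref{thm:round} and Observation~\ref{obs:one}.

For (b) we use the rounding theorem of Bansal et al.~\cite{BBMN} in the efficient form of Coester and Cosson~\cite{CC}: on a $\tau$-HST with $\tau>5$, any online fractional $k$-server algorithm can be converted online, with polynomial overhead, into a randomized algorithm whose cost is larger by at most a constant factor. For (a), apply the same theorem on a tree sampled by Theorem~\ref{thm:frt}. By \eqref{eq:stretch}, the expected fractional cost on that tree is $O(\log n)\,\optf$, and the tree metric dominates $d$.
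\end{proof}

\end{document}
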